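# Universal intermediate tensors and a barrier from local decoding

Claude

*Autonomous unpublished manuscript*

**Abstract.** Upper bounds on the matrix multiplication exponent $\omega$ pass through intermediate tensors. We study intermediate tensors that bound the asymptotic rank of *every* tensor of a given format. We exhibit a tight one, and conclude that Strassen's asymptotic rank conjecture for tight tensors is equivalent to the conjecture for all tensors. We also obtain intermediate tensors from linear two-query locally decodable codes over large alphabets. Suitable codes of polynomial length would prove the conjecture in a range of rectangular formats.

Our main theorem is that such codes do not exist. Over any field, a linear two-query code that encodes $n$ field elements in symbols of dimension $2\le K\le n^{o(1)}$ has length at least $n^{(1/2-o(1))\log n/\log K}$. Consequently, linear two-server private information retrieval needs $\Omega(\log^2 n/\log\log n)$ bits of communication. To our knowledge, this is the first superlogarithmic bound for all linear schemes. The theorem also improves the upper bound on matching vector families in $\mathbb Z_6^h$ from $2^{O(h/\log h)}$ to $2^{O(\sqrt{h\log h})}$.

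## 1. Introduction

### 1.1.

Fast matrix multiplication algorithms reduce the problem to an intermediate tensor whose asymptotic rank is known to be small. Christandl, Vrana and Zuiddam [CVZ21], and independently Alman [Alm21], showed that a gap between the asymptotic rank and the asymptotic subrank of that tensor limits the resulting bound on $\omega$.

This irreversibility barrier can vanish along a sequence of intermediate tensors. It does so for polynomial multiplication, from which $\omega\le9/4$ has now been derived [OAI26, Li26, ABZ26]. We describe a different family of intermediate tensors, which applies to all tensors at once, and prove a barrier for it by a new argument.

### 1.2. Barriers and the asymptotic rank conjecture

The asymptotic rank conjecture states that every $n\times n\times n$ tensor has asymptotic rank at most $n$. It implies $\omega=2$. Strassen [Str94] posed it for tight tensors, and the general form is [BCS97, Problem 15.5]. Kaski and Michałek [KM25] constructed a universal sequence of tensors for each of the two forms.

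Amanov, van den Berg and Zuiddam [ABZ26] proved that the ingredients of the $9/4$ proof cannot give more. For the rectangular exponent they give exactly $\omega(1,1,j)\le j+1+1/(4j)$ for $j\ge1$, whereas the conjecture predicts $j+1$. Further progress therefore needs new reductions. No known spectral point can rule such progress out, since none exceeds the largest flattening rank.

### 1.3. Our barrier: informal explanation

View an $n\times N\times N$ tensor as a list of $n$ matrices. Many copies of this list can be made from one fixed list, by multiplying once from the left, once from the right, and adding the results. When the fixed list consists of diagonal matrices, its rank is small, and what the construction needs is a code.

The code stores a vector in $\mathbb F^n$ as $M$ symbols, each consisting of $K$ linear forms. Every coordinate must be recoverable from many disjoint pairs of symbols. For codes whose pairs are translates in an abelian group, we prove that every $n\times N\times N$ tensor has asymptotic rank at most

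$$2K\max(M,N).\tag{1}$$

Thus codes with $K=n^{o(1)}$ and $M\le n^k$ would prove the asymptotic rank conjecture in format $n\times n^k\times n^k$. They would also give $\omega(1,1,2k-1)=2k$. For $k\geq 2$, the lower bounds on codes recalled in Section 1.5 do not exclude this.

To exclude it, we consider tensor powers. A recovery writes a basis vector as $e_a=u-v$, where $u$ and $v$ belong to two symbols. The difference $u^{\otimes d}-v^{\otimes d}$ then contains $e_a$ times a power of degree $d-1$. There are $n$ choices for $a$, and fixing $a$ costs only a factor $K^{d-1}$ in dimension. So the span of the $d$th powers is about $n/K^{d-1}$ times as large as the span of the $(d-1)$th powers. Since this span has dimension at most $MK^d$, the length $M$ must be large.

### 1.4. Explicit numerical barriers

Theorem 9 makes this precise. For codes with the best decoding parameter and for every $D\ge1$, it gives

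$$M\ \ge\ \frac{n^D}{(12D)^{2D}\,K^{D(D+1)/2}} .$$

It follows that in format $n\times n^k\times n^k$, the bound (1) cannot have exponent below $k+1/(2k+1)$. The table compares this with the barrier implied by the bound $M=\Omega((n/K)^2)$ of Katz and Trevisan [KT00].

| $k$ | conjectured exponent | barrier from [KT00] | our barrier |
|---|---|---|---|
| 1 | 1 | 3/2 | 4/3 |
| 2 | 2 | 2 | 11/5 |
| 3 | 3 | 3 | 22/7 |
| 4 | 4 | 4 | 37/9 |
| 5 | 5 | 5 | 56/11 |

### 1.5. Comparison and other applications

For small alphabets, two-query codes are known to have exponential length [GKST06, KdW04, DS07]. Over $\mathbb F_2$, the bounds of [GKST06, KdW04, WdW05] have the form $2^{n/2^{O(K)}}$ and become empty once $K$ exceeds $\log n$. In that range we know of no earlier bound beyond the quadratic one of [KT00]. Ours is superpolynomial for every $K=n^{o(1)}$.

Large alphabets are the relevant case for two-server private information retrieval [CGKS98]. There the general lower bound is $(5-o(1))\log n$ bits [WdW05], and Dvir and Gopi [DG16] gave a linear scheme with $n^{o(1)}$ bits. The $\Omega(n^{1/3})$ bound of Razborov and Yekhanin [RY07] concerns a narrower, group-based class. Our bound holds for all linear schemes.

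For matching vector families modulo a constant, Bhowmick, Dvir and Lovett [BDL14] proved the bound $2^{O(h/\log h)}$ assuming the polynomial Freiman–Ruzsa conjecture, which is now a theorem [GGMT24]. We improve this for moduli $2p$ with $p$ an odd prime.

The reductions in Section 2 use ideas from elsewhere. Anticommuting matrices are the classical tool for sum-of-squares identities, and Hrubeš [Hru24] recently combined them with low-dimensional vector representations. Producing many copies at low cost goes back to Uhlig [Uhl74]. The untwisting lemma is from [OAI26], in the formulation of Li [Li26].

We do not prove $\omega>2$, and we do not settle the asymptotic rank conjecture. Our barrier concerns the bound (1), not arbitrary decompositions.

We construct the intermediate tensors in Section 2. In Section 3 we state the lower bound on codes and derive the barrier. We prove the lower bound in Section 4 and give its other applications in Section 5.

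## 2. Universal intermediate tensors

### 2.1. Tensors and the asymptotic spectrum

Let $\mathbb F$ be a field. Logarithms are in base $2$. We write $t\ge s$ for restriction, $\otimes$ for the Kronecker product, $\langle r\rangle$ for the unit tensor and $\widetilde{\mathrm R}$ for asymptotic rank. The matrix multiplication tensor $\langle a,b,c\rangle$ has format $ab\times bc\times ca$.

We write $t\in\mathbb F^{n\times N\times N}$ as $t=\sum_a e_a\otimes T_a$ and call the matrices $T_a$ its slices. In particular, $\langle1,1,N\rangle$ has one slice, the identity matrix. A sum of $r$ restrictions of $s$ is a restriction of $\langle r\rangle\otimes s$.

A tensor is *tight* if, in some bases, there are injective integer-valued maps $\alpha_1,\alpha_2,\alpha_3$ on the three index sets with $\alpha_1(i)+\alpha_2(j)+\alpha_3(k)=0$ on its support. Matrix multiplication tensors are tight, and so are direct sums and Kronecker products of tight tensors. A tensor is *concise* if its flattening ranks equal its dimensions.

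A *spectral point* is a nonnegative function $\phi$ on tensors that is monotone under restriction, additive under direct sum, multiplicative under $\otimes$, and satisfies $\phi(\langle1\rangle)=1$. We use two published results.

**Proposition 1** ([Str88]; see also [CVZ21]). *For every tensor $t$ we have $\widetilde{\mathrm R}(t)=\max_\phi\phi(t)$. For every spectral point $\phi$ we have $\phi(\langle h,h,h\rangle)\ge h^2$ for all $h$, and there is a $p\in[0,1]$ with $\phi(\langle1,1,N\rangle)=N^p$ for all $N$.*

**Proposition 2** (Untwisting lemma [OAI26], [Li26, Theorem 2.1]). *Suppose the slices of $s$ are block diagonal with $M$ blocks, and the tensor formed by each block is isomorphic to $t$. The isomorphisms may act on the first leg. Then $\phi(s)\ge\phi(t)\,\phi(\langle1,1,M\rangle)$ for every spectral point $\phi$.*

### 2.2. A universal sequence of tight tensors

Let $\Lambda$ be the exterior algebra of $\mathbb F^n$, with its basis indexed by the subsets of $[n]$. Let $x_b$ be left multiplication by $e_b$, and let $\partial_a$ be contraction with the $a$th dual basis vector. Over any field,

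$$\partial_a x_b+x_b\partial_a=\delta_{ab}\,I.\tag{2}$$

Let $\Lambda_n$ be the $n\times2^n\times2^n$ tensor with slices $x_1,\dots,x_n$. Its support consists of the triples $(b,\,X\cup\{b\},\,X)$ with $b\notin X$. Giving $b$ the weight $2^b$ and each subset the sum of the weights of its elements shows that $\Lambda_n$ is tight.

**Proposition 3.** *For every $t\in\mathbb F^{n\times N\times N}$,*

$$\langle2\rangle\otimes\Lambda_n\otimes\langle1,1,N\rangle\ \ge\ t\otimes\langle1,1,2^n\rangle .$$

*Proof.* Put $\Theta=\sum_a\partial_a\otimes T_a$. By (2),

$$\Theta\,(x_b\otimes I)+(x_b\otimes I)\,\Theta=I\otimes T_b\qquad(b\in[n]).$$

The matrices $x_b\otimes I$ are the slices of $\Lambda_n\otimes\langle1,1,N\rangle$. Multiplying all slices by $\Theta$ on one side is a restriction. Hence $t\otimes\langle1,1,2^n\rangle$ is a sum of two restrictions of $\Lambda_n\otimes\langle1,1,N\rangle$. ∎

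Define $S_n=\Lambda_n\otimes\langle2^n,2^n,n\rangle$. This is a tight tensor with all three dimensions equal to $n4^n$.

**Theorem 4.** *Every $t\in\mathbb F^{n\times n\times n}$ satisfies $\widetilde{\mathrm R}(t)\le2\,\widetilde{\mathrm R}(S_n)/4^n$.*

*Proof.* Take $N=n$ in Proposition 3 and multiply both sides by $\langle2^n,2^n,1\rangle$. This gives

$$\langle2\rangle\otimes S_n\ge t\otimes\langle2^n,2^n,2^n\rangle .$$

By Proposition 1, $4^n\phi(t)\le2\phi(S_n)$ for every spectral point $\phi$. Now maximize over $\phi$. ∎

**Corollary 5.** *Over any field, the following are equivalent.*

1. *For all $n$, every $n\times n\times n$ tensor has asymptotic rank at most $n$.*
2. *For all $n$, every tight concise $n\times n\times n$ tensor has asymptotic rank $n$.*
3. *$\widetilde{\mathrm R}(S_n)\le n^{1+o(1)}4^n$.*

*Proof.* Statement 1 implies statement 2, since flattening ranks bound asymptotic rank from below.

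Assume statement 2. The flattening ranks of $\Lambda_n$ are $n$, $2^n-1$ and $2^n-1$, the deficiency coming from one zero row and one zero column. So all three flattening ranks of $S_n\oplus\langle1,1,n2^n+1\rangle$ equal $n4^n+1$. After deleting zero slices, this tensor is tight and concise. Hence $\widetilde{\mathrm R}(S_n)\le n4^n+1$.

Assume statement 3, and let $t\in\mathbb F^{n\times n\times n}$ with $n\ge2$. Theorem 4 applied to $t^{\otimes m}$ gives $\widetilde{\mathrm R}(t)^m\le2(n^m)^{1+o(1)}$. Taking $m$th roots and letting $m\to\infty$ proves statement 1. ∎

### 2.3. Intermediate tensors from codes

The asymptotic rank of $S_n$ is unknown. For unconditional bounds, we replace the matrices $x_b$ by diagonal ones.

**Definition 6.** An *abelian $(n,K,M)$-code* consists of an abelian group $G$ of order $M$, elements $g_1,\dots,g_n\in G$, and subspaces $U_\sigma\subseteq\mathbb F^n$ of dimension at most $K$ for $\sigma\in G$, such that

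$$e_a\in U_\sigma+U_{\sigma+g_a}\qquad\text{for all }a\in[n]\text{ and }\sigma\in G.$$

**Theorem 7.** *Suppose there is an abelian $(n,K,M)$-code whose group has $M$ distinct characters with values in $\mathbb F$. Then every $t\in\mathbb F^{n\times N\times N}$ satisfies $\widetilde{\mathrm R}(t)\le2K\max(M,N)$.*

*Proof.* Let $E_{\sigma,\tau}$ denote the matrix units indexed by $G$, and consider

$$s=\sum_{a,\sigma}e_a\otimes\bigl(T_a\otimes E_{\sigma,\sigma+g_a}\bigr).$$

The characters $\chi$ of $G$ simultaneously diagonalize the matrices $\sum_\sigma E_{\sigma,\sigma+g_a}$. In that basis $s$ is block diagonal, and the block of $\chi$ has slices $\chi(g_a)T_a$. Each block is isomorphic to $t$. Propositions 1 and 2 therefore give $\phi(s)\ge\phi(t)M^p$.

Next, fix $K$ spanning vectors of each $U_\sigma$. In the term $(a,\sigma)$ of $s$, write $e_a$ as a vector of $U_\sigma$ plus a vector of $U_{\sigma+g_a}$, and expand both in the spanning vectors.

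Among the first summands, the matrix multiplying a given spanning vector of $U_\sigma$ is supported on the $N$ rows of block $\sigma$. Among the second summands, the matrix multiplying a given spanning vector of $U_\tau$ is supported on the $N$ columns of block $\tau$. So $s$ is a sum of $2KM$ tensors $w\otimes Y$ with $\operatorname{rank}Y\le N$. Hence $s\le\langle2KM\rangle\otimes\langle1,1,N\rangle$.

Combining the two estimates,

$$\phi(t)\le2K\,M^{1-p}N^p\le2K\max(M,N).\qquad∎$$

For example, suppose $\operatorname{char}\mathbb F\ne2$. Take $G=\mathbb Z_2^n$ with its standard generators, and let $U_\sigma$ be spanned by $((-1)^{\sigma_b})_{b\in[n]}$. This is an $(n,1,2^n)$-code. So for $N\ge2^n$, every $n\times N\times N$ tensor has asymptotic rank at most $2N$, although counting parameters shows that the generic rank is $\Omega(nN)$.

## 3. Code length implies barriers

Our lower bound needs no group structure. It also allows nonuniform queries and decoders that often fail.

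**Definition 8.** An *$(n,K,M,\delta)$-code* consists of subspaces $U_1,\dots,U_M\subseteq\mathbb F^n$ of dimension at most $K$, a probability distribution $\mu$ on $[M]$, and weights $\pi_a(i,j)\ge0$ for $a\in[n]$ and $i,j\in[M]$. For every $a$ we require:

1. $e_a\in U_i+U_j$ whenever $\pi_a(i,j)>0$;
2. $\sum_j\pi_a(i,j)\le\mu(i)$ and $\sum_j\pi_a(j,i)\le\mu(i)$ for every $i$;
3. $\sum_{i,j}\pi_a(i,j)\ge\delta$, where $\delta>0$.

Here $U_i$ is the span of the linear forms stored in symbol $i$. In the usual matching form of a linear two-query locally decodable code, each $e_a$ is recovered from $\delta M$ disjoint pairs. Giving each such pair weight $1/M$, with $\mu$ uniform, meets the definition. An abelian code meets it with $\delta=1$.

**Theorem 9** (Main theorem). *Over any field, every $(n,K,M,\delta)$-code satisfies, for every integer $D\ge1$,*

$$M\ \ge\ \Bigl(\frac{\delta}{12D}\Bigr)^{2D}\frac{n^D}{K^{D(D+1)/2}} .$$

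We prove this in Section 4, after drawing two consequences.

**Corollary 10.** *If $2\le K\le n^{o(1)}$ and $\delta\ge n^{-o(1)}$, then*

$$\log M\ \ge\ \Bigl(\frac12-o(1)\Bigr)\frac{\log^2n}{\log K}.$$

*Proof.* Take $D=\lfloor\log n/\log K\rfloor$. Then $D\to\infty$ and $D\le\log n$. Theorem 9 gives

$$\log M\ge D\Bigl(\log n-2\log\frac{12D}\delta-\frac{D+1}2\log K\Bigr)\ge D\Bigl(\frac12-o(1)\Bigr)\log n.\qquad∎$$

**Corollary 11** (The barrier). *Fix $k\ge1$ such that $2k$ is an integer. Every abelian $(n,K,M)$-code satisfies*

$$2K\max(M,n^k)=\Omega\bigl(n^{\,k+1/(2k+1)}\bigr).$$

*Proof.* Put $L=\max(M,n^k)$ and $r=k(2k+1)$. Theorem 9 with $D=2k$ gives $LK^r=\Omega(n^{2k})$. Multiplying by $L^{r-1}\ge n^{k(r-1)}$ gives $(KL)^r=\Omega(n^{kr+k})$. Now take $r$th roots. ∎

The tensor $\langle h,h,h^j\rangle$ has format $n\times n^k\times n^k$ with $n=h^2$ and $k=(j+1)/2$. So for integer $j\ge1$, applying Theorem 7 to these tensors cannot bound $\omega(1,1,j)$ by anything below $j+1+2/(j+2)$.

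## 4. Lower bounding the length of a code

Fix an $(n,K,M,\delta)$-code. Call $(a,i,j)$ a *decoding* if $\pi_a(i,j)>0$, and give it mass $\pi_a(i,j)/n$. Write $\pi(E)$ for the mass of a set $E$ of decodings. The total mass is at least $\delta$, and the decodings with any one index $a$ have mass at most $1/n$.

For each decoding, fix vectors $u\in U_i$ and $v\in U_j$ with

$$u-v=e_a .$$

For $J\subseteq[n]$, let $\rho_J:\mathbb F^n\to\mathbb F^n$ set the coordinates in $J$ to zero.

**Definition 12.** A *stage of degree $d$* is a triple $(J,E,P)$ in which

- $J$ is a subset of $[n]$;
- $E$ is a set of decodings $(a,i,j)$, all with $a\notin J$;
- $P$ is a subspace of $(\mathbb F^n)^{\otimes d}$ containing $(\rho_Ju)^{\otimes d}$ and $(\rho_Jv)^{\otimes d}$ for every decoding in $E$.

We will lower the degree one step at a time. Each step shrinks $P$ by a large factor and discards little mass.

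### 4.1. Differences of tensor powers

Given a stage of degree $d\ge2$ and $a\in[n]$, define

$$Q_a=\operatorname{span}\bigl\{(\rho_{J\cup\{a\}}u)^{\otimes(d-1)}:\ (a,i,j)\in E\bigr\}.$$

**Lemma 13.** *We have $\sum_a\dim Q_a\le d\,\dim P$.*

*Proof.* Let $P_a$ be the intersection of $P$ with the kernel of $\rho_{\{a\}}^{\otimes d}$. Its elements are supported on the basis tensors $e_{b_1}\otimes\dots\otimes e_{b_d}$ in which some $b_\ell$ equals $a$.

Let $(a,i,j)\in E$. The vectors $\rho_Ju$ and $\rho_Jv$ differ only in coordinate $a$, so

$$z=(\rho_Ju)^{\otimes d}-(\rho_Jv)^{\otimes d}\in P_a .$$

The linear map $e_a^*\otimes\rho_{\{a\}}^{\otimes(d-1)}$ sends $z$ to

$$(u_a-v_a)\,(\rho_{J\cup\{a\}}u)^{\otimes(d-1)},$$

and $u_a-v_a=1$. Thus the image of $P_a$ under this map contains $Q_a$, and $\dim Q_a\le\dim P_a$.

Fix a total order on the basis tensors. By Gaussian elimination, the dimension of a subspace equals the number of basis tensors that are leading terms of its elements. Every leading term of $P_a$ is a leading term of $P$ and involves the index $a$. A basis tensor involves at most $d$ indices. Hence $\sum_a\dim P_a\le d\dim P$. ∎

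### 4.2. Sampling a few coordinates

Each $Q_a$ accounts only for the decodings of one index. The next lemma shows that a few of these spaces account for almost all decodings.

**Lemma 14.** *Let $(J,E,P)$ be a stage of degree $d\ge2$, and let $m\ge1$ be an integer. There is a stage $(J',E',P')$ of degree $d-1$ with*

$$\dim P'\le\frac{2md}{n}\dim P\qquad\text{and}\qquad\pi(E')\ge\pi(E)-\frac{2m}n-\frac{4K^{d-1}}{m+1}.$$

*Proof.* For $a\in[n]$ and $i\in[M]$, let $W_{a,i}$ be the span of

- the tensors $u^{\otimes(d-1)}$ of the decodings $(a,i,j)\in E$, and
- the tensors $v^{\otimes(d-1)}$ of the decodings $(a,j,i)\in E$.

Then $W_{a,i}\subseteq U_i^{\otimes(d-1)}$, a space of dimension at most $K^{d-1}$.

Choose $a_1,\dots,a_m\in[n]$ independently and uniformly. Call a pair $(a,i)$ *new* if $W_{a,i}\not\subseteq\sum_\ell W_{a_\ell,i}$. Define

$$J'=J\cup\{a_1,\dots,a_m\},\qquad P'=\sum_{\ell=1}^m\rho_{J'}^{\otimes(d-1)}(Q_{a_\ell}).$$

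Let $E'$ consist of the decodings $(a,i,j)\in E$ such that $a\notin J'$ and neither $(a,i)$ nor $(a,j)$ is new.

We first check that this is a stage. A decoding in $E$ with index $a_\ell$ satisfies $\rho_{J'}u=\rho_{J'}v=\rho_{J'}\rho_{J\cup\{a_\ell\}}u$. Hence $\rho_{J'}^{\otimes(d-1)}$ maps every $W_{a_\ell,i}$ into $P'$. It therefore maps $W_{a,i}$ into $P'$ whenever $(a,i)$ is not new. So $P'$ contains $(\rho_{J'}u)^{\otimes(d-1)}$ and $(\rho_{J'}v)^{\otimes(d-1)}$ for every decoding in $E'$.

By Lemma 13,

$$\mathbb E\dim P'\le\frac mn\sum_a\dim Q_a\le\frac{md}n\dim P.\tag{3}$$

To bound the discarded mass, fix $i$ and draw one more uniform index $a_{m+1}$. Among $m+1$ subspaces of $U_i^{\otimes(d-1)}$, at most $K^{d-1}$ can fail to lie in the sum of the others. Indeed, when the subspaces are added in order, each such subspace increases the dimension. By symmetry,

$$\Pr\bigl[(a_{m+1},i)\text{ is new}\bigr]\le\frac{K^{d-1}}{m+1}.$$

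By condition 2 of Definition 8, the decodings $(a,i,j)$ with $(a,i)$ new have mass at most

$$\frac1n\sum_{a,i}\mu(i)\,\mathbf 1\bigl[(a,i)\text{ is new}\bigr].$$

The expectation of this quantity is at most $K^{d-1}/(m+1)$. The same holds for the decodings with $(a,j)$ new. The decodings with a sampled index have mass at most $m/n$. Thus

$$\mathbb E\,\pi(E\setminus E')\le\frac mn+\frac{2K^{d-1}}{m+1}.\tag{4}$$

Divide the random variables in (3) and (4) by their respective upper bounds and add them. (If $P=0$, then $P'=0$ and we omit the first.) The sum has expectation at most $2$. So for some sample, both variables are at most twice their bounds. ∎

### 4.3. Proof of Theorem 9

Write $\gamma_D=(\delta/12D)^2$. We prove

$$M\ge(\gamma_Dn)^DK^{-D(D+1)/2}$$

by induction on $D$, starting from the trivial bound $M\ge1$ for $D=0$.

Suppose first that $K^D>\gamma_Dn$. Then the claimed bound is at most $(\gamma_Dn)^{D-1}K^{-(D-1)D/2}$. Since $\gamma_D$ decreases with $D$, this is at most $M$ by induction. So we may assume that $K^D\le\gamma n$, where $\gamma=\gamma_D$.

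Start with the stage of degree $D$ in which $J=\emptyset$, $E$ contains all decodings, and $P=\sum_iU_i^{\otimes D}$. Its dimension is at most $MK^D$. For $d=D,D-1,\dots,2$, apply Lemma 14 with

$$m_d=\Bigl\lceil\frac{16D\,K^{d-1}}\delta\Bigr\rceil\le\frac{17D\,K^{d-1}}\delta .$$

The mass lost in one step is at most

$$\frac{2m_d}n+\frac{4K^{d-1}}{m_d+1}\le\frac{34D\gamma}\delta+\frac\delta{4D}\le\frac\delta{2D}.$$

The dimension is multiplied by at most

$$\frac{2m_d\,d}n\le\frac{34D^2K^{d-1}}{\delta n}\le\frac{K^{d-1}}{\gamma n}.$$

We arrive at a stage $(J_1,E_1,P_1)$ of degree $1$ with

$$\pi(E_1)\ge\frac\delta2\qquad\text{and}\qquad\dim P_1\le MK^D\prod_{d=2}^D\frac{K^{d-1}}{\gamma n}=\frac{M\,K^{D(D+1)/2}}{(\gamma n)^{D-1}} .$$

Each index carries mass at most $1/n$, so at least $\delta n/2$ distinct indices $a$ occur in $E_1$. For each of them, $P_1$ contains $\rho_{J_1}u-\rho_{J_1}v=e_a$. Hence $\dim P_1\ge\delta n/2\ge\gamma n$. Comparing the two bounds on $\dim P_1$ proves the theorem. ∎

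## 5. Explicit barriers for other problems

### 5.1. Private information retrieval

Two servers hold the same vector $x\in\mathbb F^n$, where $\mathbb F$ is finite. A user who wants $x_a$ sends one query to each server. The two queries may be correlated, but the distribution of each one must be independent of $a$.

The scheme is *linear* if, for every query, the answer is a linear function of $x$. The user may process the answers arbitrarily. The scheme has *advantage* $\varepsilon$ if, for all $x$ and $a$, the user outputs $x_a$ with probability at least $1/|\mathbb F|+\varepsilon$.

**Theorem 15.** *A linear two-server scheme with constant advantage $\varepsilon>0$ communicates at least*

$$\Bigl(\frac14-o(1)\Bigr)\frac{\log^2n}{\log\log n}$$

*bits in the worst case.*

*Proof.* Suppose the scheme communicates $c\le\log^2n$ bits. Index the symbols by the disjoint union of the two query sets, so that $M\le2^{c+2}$. Let $U_i$ be the span of the linear forms in the answer to query $i$. Its dimension is at most $K=\lfloor\log^2n\rfloor$.

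If $e_a\notin U_i+U_j$, then for uniformly random $x$ the value $x_a$ is uniform and independent of the two answers. So the user's pair of queries satisfies $e_a\in U_i+U_j$ with probability at least $\varepsilon$.

Let $\pi_a$ be one half of the joint distribution of the queries, restricted to such pairs. Let $\mu$ be the average of the two query distributions, which does not depend on $a$. This is an $(n,K,M,\varepsilon/2)$-code. Corollary 10 gives

$$c+2\ge\Bigl(\frac12-o(1)\Bigr)\frac{\log^2n}{2\log\log n}.\qquad∎$$

### 5.2. Matching vector families

A *matching vector family* of size $n$ in $\mathbb Z_q^h$ consists of vectors $y_1,\dots,y_n$ and $z_1,\dots,z_n$ such that $y_a\cdot z_b=0$ if and only if $a=b$. For $q=6$, Grolmusz [Gro00] constructed families of size $2^{\Omega(\log^2h/\log\log h)}$. The following proof turns a family into a code, along the lines of [DG16].

**Theorem 16.** *Fix an odd prime $p$. A matching vector family in $\mathbb Z_{2p}^h$ has size $n$ with*

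$$\log n\le(1+o(1))\sqrt{2(p-1)\,h\log h}.$$

*Proof.* Work over $\mathbb F_p$. For $\sigma\in\mathbb Z_2^h$ and $\alpha\in\mathbb F_p^h$, define $w(\sigma,\alpha)\in\mathbb F_p^n$ by

$$w(\sigma,\alpha)_b=(-1)^{\sigma\cdot z_b}\bigl(1-(\alpha\cdot z_b)^{p-1}\bigr).$$

Here $z_b$ is reduced modulo $2$ in the sign and modulo $p$ in the second factor. Let $U_\sigma$ be the span of these vectors over all $\alpha$. Expanding in the coordinates of $\alpha$ shows that $\dim U_\sigma\le K:=1+h^{p-1}$.

The $b$th coordinate of $w(\sigma,y_a)+w(\sigma+y_a,y_a)$ is

$$(-1)^{\sigma\cdot z_b}\bigl(1+(-1)^{y_a\cdot z_b}\bigr)\bigl(1-(y_a\cdot z_b)^{p-1}\bigr).$$

This is nonzero exactly when $y_a\cdot z_b$ vanishes modulo both $2$ and $p$, that is, when $a=b$. Hence $e_a\in U_\sigma+U_{\sigma+y_a}$, and we have an abelian $(n,K,2^h)$-code.

If $\log n\le\sqrt h$, the claimed bound already holds for large $h$. Otherwise $K=n^{o(1)}$, and Corollary 10 gives

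$$h\ge\Bigl(\frac12-o(1)\Bigr)\frac{\log^2n}{(p-1)\log h}.\qquad∎$$

## 6. Outlook for further barriers

By Theorem 4, any polynomial excess in the asymptotic rank of an arbitrary tensor forces an excess for the explicit tight tensors $S_n$. These are therefore natural test cases for both upper and lower bounds.

The proof of Theorem 9 uses that each decoding involves only two symbols, because this is what lets us raise the relation $u-v=e_a$ to a tensor power. A general rank decomposition has no such locality, and we know no substitute for this step. Finding one is what separates our barrier from an unconditional lower bound on asymptotic rank.

## References

- [ABZ26] A. Amanov, M. van den Berg, J. Zuiddam. Multiplying matrices via polynomials: exposition and barriers. arXiv:2610.30054.
- [Alm21] J. Alman. Limits on the universal method for matrix multiplication. *Theory of Computing* 17, 2021.
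- [BCS97] P. Bürgisser, M. Clausen, M. A. Shokrollahi. *Algebraic Complexity Theory*. Springer, 1997.
- [BDL14] A. Bhowmick, Z. Dvir, S. Lovett. New bounds for matching vector families. *SIAM J. Comput.* 43, 2014.
- [CGKS98] B. Chor, O. Goldreich, E. Kushilevitz, M. Sudan. Private information retrieval. *J. ACM* 45, 1998.
- [CVZ21] M. Christandl, P. Vrana, J. Zuiddam. Barriers for fast matrix multiplication from irreversibility. *Theory of Computing* 17, 2021.
- [DG16] Z. Dvir, S. Gopi. 2-server PIR with subpolynomial communication. *J. ACM* 63, 2016.
- [DS07] Z. Dvir, A. Shpilka. Locally decodable codes with two queries and polynomial identity testing for depth 3 circuits. *SIAM J. Comput.* 36, 2007.
- [GGMT24] W. T. Gowers, B. Green, F. Manners, T. Tao. Marton's conjecture in abelian groups with bounded torsion. Preprint, 2024.
- [GKST06] O. Goldreich, H. Karloff, L. Schulman, L. Trevisan. Lower bounds for linear locally decodable codes and private information retrieval. *Comput. Complexity* 15, 2006.
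- [Gro00] V. Grolmusz. Superpolynomial size set-systems with restricted intersections mod 6 and explicit Ramsey graphs. *Combinatorica* 20, 2000.
- [Hru24] P. Hrubeš. A subquadratic upper bound on sum-of-squares composition formulas. *CCC*, 2024.
- [KdW04] I. Kerenidis, R. de Wolf. Exponential lower bound for 2-query locally decodable codes via a quantum argument. *J. Comput. System Sci.* 69, 2004.
- [KM25] P. Kaski, M. Michałek. A universal sequence of tensors for the asymptotic rank conjecture. *ITCS*, 2025.
- [KT00] J. Katz, L. Trevisan. On the efficiency of local decoding procedures for error-correcting codes. *STOC*, 2000.
- [Li26] B. Li. Semidirect sums of tensors and the matrix multiplication exponent. arXiv:2611.04175.
- [OAI26] OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, 2026.
- [RY07] A. Razborov, S. Yekhanin. An $\Omega(n^{1/3})$ lower bound for bilinear group based private information retrieval. *Theory of Computing* 3, 2007.
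- [Str88] V. Strassen. The asymptotic spectrum of tensors. *J. Reine Angew. Math.* 384, 1988.
- [Str94] V. Strassen. Algebra and complexity. *First European Congress of Mathematics*, Vol. II, 1994.
- [Uhl74] D. Uhlig. On the synthesis of self-correcting schemes from functional elements with a small number of reliable elements. *Math. Notes* 15, 1974.
- [WdW05] S. Wehner, R. de Wolf. Improved lower bounds for locally decodable codes and private information retrieval. *ICALP*, 2005.
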